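# Determinants and Traces from Polylogarithmically Many Ridge Regressions

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $A$ be an $n\times n$ matrix with $m$ nonzero entries of $O(\log n)$ bits and polynomial condition number. We show that $|\det A|$ can be approximated to within a factor $1+\varepsilon$ by solving $\tilde O(1/\varepsilon^2)$ ridge regression problems. Each problem has dimension $\tilde O(n)$ and $\tilde O(m)$ nonzero entries of $O(\log n)$ bits, and only its optimal value is needed, to within any fixed polynomial factor. The standard reductions use about $n$ solves, and we prove that $\Omega(n)$ are necessary if every solve is with $A$ itself.

It follows that, at every sparsity, the following tasks have the same complexity up to polylogarithmic factors: approximating the ridge value, approximating the determinant, computing a specified eigenvalue, and computing the statistical dimension to constant additive error. Each is at least as hard as estimating $\operatorname{tr}(XYZ)$ to within $\|X\|\|Y\|\|Z\|$. Combined with a recent solver of Kelner, the reduction performs all of these tasks in $\tilde O(mn)$ bit operations. The main tool is an unbiased trace estimator whose variance is $O(\log n)$, where Hutchinson's estimator has variance of order $n$.

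## 1 Introduction

For $A\in\mathbb R^{n\times d}$, $b\in\mathbb R^n$ and $\lambda>0$, the ridge regression problem has optimal value

$$\mathrm{Opt}=\min_x\ \|Ax-b\|^2+\lambda\|x\|^2=\lambda\, b^{\mathsf T}(AA^{\mathsf T}+\lambda I)^{-1}b .$$

Sketching algorithms, such as those of Chowdhury, Yang and Drineas [8] and of Kacham and Woodruff [11], shrink a large $d$ to roughly $n$. They then spend about $n^\omega$ time on the square problem that remains, where $\omega$ is the exponent of matrix multiplication. The lower bounds of [11] concern sketch size and communication. They leave open how hard the square problem is. We study this question in the regime for which such algorithms are designed: the entries have few bits, $\|A\|^2/\lambda$ is polynomially bounded, and an approximate answer suffices.

Regression asks about the action of an inverse on one vector. It therefore looks easier than a determinant or the trace of a matrix product, which involve all $n$ directions at once. The known reductions support this impression.

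- Cramer's rule computes a determinant from $n$ solves.
- The denominators of one exact rational solution usually reveal most of the determinant [1], but this needs on the order of $n$ bits per coordinate.
- Hutchinson's estimator [10] approximates $\operatorname{tr}B$ from $k$ matrix-vector products, with error of order $\sqrt{n/k}$ when $\|B\|\le1$. Applied to a matrix logarithm, it needs about $n$ products to find the determinant to within a constant factor.

We show that polylogarithmically many solves suffice, even very inaccurate ones.

Throughout, $\kappa\ge\max(n,2)$ bounds the numerical parameters, $m\ge n$ bounds the number of nonzero entries, and $\tilde O$ hides powers of $\log\kappa$. Time is measured in bit operations on a RAM. The main case is $\kappa=n^{O(1)}$.

**Definition 1.1 (Ridge oracle).** An *$\alpha$-ridge oracle* receives a square integer matrix and an integer vector, with $\lambda=1$. With probability at least $2/3$ it returns a number in $[\mathrm{Opt},\alpha\,\mathrm{Opt}]$.

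An algorithm that finds an $\alpha$-approximate solution gives such an oracle, since we can evaluate the cost of its output.

**Theorem 1.2.** *Let $A$ be an $n\times n$ integer matrix with at most $m$ nonzero entries, each at most $\kappa$ in absolute value, and with $\|A^{-1}\|\le\kappa$. Let $\alpha\le\kappa$ and $1/\kappa\le\varepsilon\le1$. With probability at least $9/10$, one can compute $\ln|\det A|$ to within $\pm\varepsilon$ using $\tilde O(1/\varepsilon^2)$ calls to an $\alpha$-ridge oracle and $\tilde O(m/\varepsilon^2)$ additional time. Each call has dimension $\tilde O(n)$, has $\tilde O(m)$ nonzero entries, and has entries of $O(\log\kappa)$ bits.*

The proof rests on a new trace estimator. The *signature* $\operatorname{sig}H$ of a Hermitian matrix is its number of positive eigenvalues minus its number of negative eigenvalues. A *random phased permutation* is a uniformly random permutation matrix whose ones are replaced by independent uniform complex numbers of modulus one.

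**Theorem 1.3.** *Let $M$ be any $N\times N$ Hermitian matrix. Let $V$ be a random phased permutation, and let $\mathcal C(V)=-i(I+V)(I-V)^{-1}$, which is Hermitian. Then*

$$Z=\frac\pi2\operatorname{sig}\big(M+\mathcal C(V)\big)$$

*satisfies $\mathbb E Z=\operatorname{tr}\arctan M$ and $\operatorname{Var}Z\le\frac{\pi^2}{3}(1+\ln N)$.*

With $M=\tan B$, one signature thus does the work of about $N/\log N$ of Hutchinson's samples. We then show that a ridge oracle can compute this signature exactly, without forming any dense matrix.

### 1.1 The complexity of ridge regression

The reduction has a converse, so it identifies a class of equivalent problems. We say that one problem *reduces* to another if it can be solved in $\tilde O(m)$ randomized time plus $\tilde O(1)$ calls to the other, on instances with parameters $\tilde O(n)$, $\tilde O(m)$ and $\kappa^{O(1)}$.

**Theorem 1.4.** *The following problems all reduce to one another. In each, $A$ is $n\times n$ with at most $m$ nonzero entries, and all input numbers are integers of absolute value at most $\kappa$.*

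1. *Approximate the ridge value $\mathrm{Opt}$ to within a factor $2$.*
2. *Approximate $\mathrm{Opt}$ to within a factor $1+1/\kappa$.*
3. *Given symmetric $A$ and an index $j$, find the $j$-th largest eigenvalue to within $\pm1/\kappa$.*
4. *Given that $\|A^{-1}\|\le\kappa$, approximate $\|A^{-1}\|$ to within a factor $2$.*
5. *Given that $\|A^{-1}\|\le\kappa$, approximate $|\det A|$ to within a factor $2$.*
6. *Find the statistical dimension $\mathrm{sd}_\lambda(A)=\operatorname{tr}\big(AA^{\mathsf T}(AA^{\mathsf T}+\lambda I)^{-1}\big)$ to within $\pm1/4$.*

Each of these problems is at least as hard as a scalar form of approximate matrix multiplication. Corollary 5.1 estimates $\operatorname{tr}(XYZ)$ to within $\varepsilon\|X\|\|Y\|\|Z\|$ using $\tilde O(1/\varepsilon^2)$ calls. For random sign matrices, this gives the signed triangle count to within any constant fraction of its standard deviation. We know of no way to do that with an exponent below $\omega$. A ridge algorithm with a smaller exponent would provide one, even if its approximation factor were $n^{100}$.

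The reduction also gives algorithms. With Kelner's solver [12], all six problems take $\tilde O(mn)$ bit operations when $\kappa=n^{O(1)}$ (Corollary 5.3). For sparse matrices this is $\tilde O(n^2)$, compared with $n^{\omega+o(1)}$ for dense methods. We know of no earlier $\tilde O(mn)$ bit complexity bound for problems 3, 5 and 6.

### 1.2 Lower bounds for solves with the input matrix

Our reduction calls the oracle on new matrices built from $A$, and this is unavoidable. Theorem 6.1 shows that a constant-factor approximation of the determinant needs $\Omega(n)$ queries of the form $f(A)v$. Such queries include exact ridge regression with $A$, for adaptively chosen $b$ and $\lambda$.

### 1.3 Related work and limitations

The closest earlier work is that of Bafna and Vyas [2]. They reduce rank computation to the approximate solution of linear systems, with versions for sparse and for well-conditioned inputs. We share their plan of finding a rank by random bordering and binary search. What is new here is the passage from real-valued traces and determinants to ranks.

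Musco, Netrapalli, Sidford, Ubaru and Woodruff [14] combine solvers with Hutchinson's estimator to approximate spectral sums to relative error. They also show that very accurate determinants are as hard as triangle detection. Baur and Strassen [3] showed that the exact determinant is as hard as matrix multiplication for arithmetic circuits. The use of ridge regression to apply spectral projections comes from Frostig, Musco, Musco and Sidford [9].

Theorem 1.3 draws on classical ideas. Exact averaging against Cauchy noise goes back to Lloyd [13], and Lemma 3.2 is a form of the cocycle identity for the Maslov index [6]. Lemma 3.3 adapts the factorization of the characteristic polynomial of a Haar unitary due to Bourgade, Hughes, Nikeghbali and Yor [4]. Logarithmic fluctuations for a phased permutation alone were studied by Wieand [19]. We need them after multiplication by an arbitrary fixed unitary.

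We do not prove an unconditional time lower bound. We also do not reduce exact matrix multiplication or triangle detection to regression. That would require polynomially small $\varepsilon$, where our $1/\varepsilon^2$ overhead is too large.

## 2 Preliminaries

We write $\|\cdot\|$ for the Euclidean and spectral norms. A quantity is *moderate* if it is bounded by a fixed power of $\kappa$ that is known to the algorithm. *With high probability* means with probability at least $1-\kappa^{-c}$, where the constant $c$ may be taken as large as we wish. By taking the median of $O(\log\kappa)$ calls, we may assume that the oracle is correct with high probability.

We never compute a matrix product or inverse. We store each one as part of a larger sparse linear system.

**Definition 2.1.** A complex matrix $M$ is *realizable* if we hold a representation $M=CR^{-1}D$ such that:

- $C,R,D$ have dimensions $\tilde O(n)$ and $\tilde O(m)$ nonzero entries;
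- $\|C\|,\|D\|,\|R\|,\|R^{-1}\|$ are moderate;
- the nonzero entries can be computed to any prescribed $O(\log\kappa)$ bits in total time $\tilde O(m)$.

We analyze realizations with their exact entries, and generate the bits of random real numbers on demand. Rounding occurs only in Lemma 4.3. The next two lemmas are standard in substance and are proved in Appendix A.

**Lemma 2.2.** *An explicit matrix with dimensions $\tilde O(n)$ and $\tilde O(m)$ nonzero entries, all moderate, is realizable. So is a product of $\tilde O(1)$ such matrices if each has norm at most $1$. The following operations preserve realizability:*

1. *taking the adjoint, or the real form $\begin{pmatrix}\operatorname{Re}M&-\operatorname{Im}M\\ \operatorname{Im}M&\operatorname{Re}M\end{pmatrix}$;*
2. *taking a linear combination of $\tilde O(1)$ matrices with moderate coefficients;*
3. *multiplying two matrices;*
4. *inverting a matrix whose inverse has moderate norm.*

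**Lemma 2.3.** *Let $H$ be Hermitian and realizable, and let $1/\delta$ be moderate. There is a realizable Hermitian matrix within distance $\delta$ of $f(H)$ in each of the following cases:*

1. *$f=\operatorname{sign}$ and $\|H^{-1}\|$ is moderate;*
2. *$f=\ln$, $H\succ0$ and $\|H^{-1}\|$ is moderate;*
3. *$f=\tan$ and $\|H\|\le1/2$.*

*In case 1, the new realization is real if that of $H$ is real.*

Each use of these lemmas enlarges the hidden exponents. We nest them only to constant depth.

We also use sparse subspace embeddings with little oversampling.

**Theorem 2.4 (Chenakkod, Dereziński, Dong and Rudelson [7]).** *There is an absolute constant $C_0$ with the following property. Let $0<\delta<1/3$, $k\ge C_0\log^4(k/\delta)$ and $N\ge r=\lceil 3k/2\rceil$. There is a random $r\times N$ scaled sparse sign matrix $S$, with $O(\log^4(k/\delta))$ nonzero entries per column on average, such that for each fixed $k$-dimensional subspace of $\mathbb R^N$, with probability at least $1-\delta$, every $y$ in the subspace satisfies*

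$$C_0^{-1}\|y\|\le\|Sy\|\le C_0\|y\|.$$

## 3 A Trace Estimator with Logarithmic Variance

In this section we prove Theorem 1.3. We first give an exact formula for the error of the estimator, and then write its terms as martingales.

Suppose all eigenvalues of $X$ lie in $\mathbb H=\{z\ne0:\operatorname{Re}z\ge0\}$. Let $\arg X$ be the sum of their principal arguments, with multiplicity. This is a continuous function of $X$. For a unitary $W$ without the eigenvalue $1$, put

$$\psi(W)=\arg(I-W).$$

**Lemma 3.1.** *Let $X_1(r),\dots,X_p(r)$ be square matrices that depend continuously on $r\in[0,1]$, have eigenvalues in $\mathbb H$, and equal the identity at $r=0$. Suppose $\prod_j(\det X_j(r))^{s_j}=1$ for all $r$, where $s_j\in\{\pm1\}$. Then $\sum_js_j\arg X_j(1)=0$.*

*Proof.* The function $\sum_js_j\arg X_j(r)$ is continuous, takes values in $2\pi\mathbb Z$, and vanishes at $r=0$. ∎

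For Hermitian $M$, define the unitary matrix $U=(iM-I)(iM+I)^{-1}$. Then $I-U=2(I+iM)^{-1}$. Consequently $\mathcal C(U)=M$ and $\psi(U)=-\operatorname{tr}\arctan M$.

**Lemma 3.2.** *If $V$ is unitary and both $I-V$ and $I-UV$ are invertible, then*

$$\frac\pi2\operatorname{sig}(M+\mathcal C(V))=\operatorname{tr}\arctan M+\psi(UV)-\psi(V).$$

*Moreover, $\|(M+\mathcal C(V))^{-1}\|\le2\|(I-UV)^{-1}\|$.*

*Proof.* For $r\in[0,1]$, let

$$T_r=\tfrac12\big[(I+rU)(I-rU)^{-1}+(I+rV)(I-rV)^{-1}\big].$$

Multiplying on the left by $I-rU$ and on the right by $I-rV$ shows that

$$T_r=(I-rU)^{-1}(I-r^2UV)(I-rV)^{-1}.\tag{1}$$

For $r<1$, both summands of $T_r$ have positive definite Hermitian part, so the eigenvalues of $T_r$ lie in $\mathbb H$. At $r=1$ we have $T_1=\frac i2(M+\mathcal C(V))$, which is invertible by (1). Its eigenvalues are nonzero and purely imaginary, so

$$\arg T_1=\frac\pi2\operatorname{sig}(M+\mathcal C(V)).$$

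Since $T_0=I$, we may take determinants in (1) and apply Lemma 3.1. This gives $\arg T_1=\psi(UV)-\psi(U)-\psi(V)$, which is the stated identity. For the norm bound, invert (1) at $r=1$ and use $\|I-U\|,\|I-V\|\le2$. ∎

The quantity $\psi(UV)$ is a sum of $N$ terms of constant size. The next lemma shows that they cancel almost completely, whatever $U$ is.

**Lemma 3.3.** *For every fixed $N\times N$ unitary $U$ and a random phased permutation $V$,*

$$\mathbb E\,\psi(UV)=0,\qquad \mathbb E\,\psi(UV)^2\le\frac{\pi^2}{12}\sum_{j=1}^N\frac1j .$$

*Also, $\Pr[\|(I-UV)^{-1}\|>K]\le N/K$ for all $K\ge1$.*

*Proof.* The law of $UV$ is unchanged when it is multiplied by an independent uniform phase. After this multiplication, each eigenvalue is within $1/K$ of $1$ with probability at most $1/K$. Since $UV$ is normal, a union bound proves the last claim. In particular, $I-UV$ is almost surely invertible.

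We prove the moment bounds by induction on $N$, with $\psi=0$ when $N=0$. The first column of $V$ is $\zeta e_J$, where the phase $\zeta$ and the index $J$ are uniform and independent. Write

$$V=V_0\begin{pmatrix}1&0\\0&V'\end{pmatrix},$$

where the columns of $V_0$ are $\zeta e_J$ followed by the other standard basis vectors in order. Then $V'$ is a random phased permutation of size $N-1$, independent of $(\zeta,J)$. Partition

$$W=UV_0=\begin{pmatrix}\xi&p^{\mathsf T}\\ q&W_{22}\end{pmatrix},\qquad \xi=\zeta U_{1J}.$$

Almost surely $\xi\ne1$. For $r\in[0,1]$, set $W'_r=rW_{22}+r^2qp^{\mathsf T}/(1-r\xi)$. Taking a Schur complement gives

$$\det(I-rUV)=(1-r\xi)\det(I-W'_rV').\tag{2}$$

Given $x\in\mathbb C^{N-1}$, let $u=rp^{\mathsf T}x/(1-r\xi)$. Then $rW\binom ux=\binom u{W'_rx}$. Since $W$ is unitary,

$$|u|^2+\|W'_rx\|^2=r^2\big(|u|^2+\|x\|^2\big).$$

Thus $\|W'_r\|\le r$, and $W'_1$ is unitary. All three factors in (2) are nonzero at $r=1$ as well, so Lemma 3.1 applies and gives

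$$\psi(UV)=\arg(1-\xi)+\psi(W'_1V').\tag{3}$$

Condition on $(\zeta,J)$, which fixes $W_1'$. By induction, the last term of (3) has conditional mean zero and conditional second moment at most $\frac{\pi^2}{12}\sum_{j<N}1/j$. It is therefore uncorrelated with the first term.

For fixed $J$, the first term has the Fourier series $\arg(1-\xi)=-\sum_{k\ge1}\operatorname{Im}(\xi^k)/k$ in $\zeta$. Its mean is zero, and Parseval's identity gives

$$\mathbb E_\zeta\big[\arg(1-\xi)^2\big]=\frac12\sum_{k\ge1}\frac{|U_{1J}|^{2k}}{k^2}\le\frac{\pi^2}{12}|U_{1J}|^2.$$

The first row of $U$ is a unit vector, so $\mathbb E_J|U_{1J}|^2=1/N$. This completes the induction. ∎

*Proof of Theorem 1.3.* By Lemma 3.2, almost surely $Z-\operatorname{tr}\arctan M=\psi(UV)-\psi(V)$. Apply Lemma 3.3 to $U$ and to $I$, and use $(a-b)^2\le2a^2+2b^2$. ∎

## 4 Trace Estimation from Ridge Regression

Fix an $\alpha$-ridge oracle with $\alpha\le\kappa$. Call an oracle instance *admissible* if it has dimension $\tilde O(n)$, has $\tilde O(m)$ nonzero entries, all moderate integers, and its matrix has smallest singular value at least $1$.

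**Theorem 4.1.** *Let $B$ be a realizable Hermitian matrix with $\|B\|\le1/2$. Let $\varepsilon\le 1$ with $1/\varepsilon$ moderate. Algorithm 1 uses $\tilde O(1/\varepsilon^2)$ oracle calls and $\tilde O(m/\varepsilon^2)$ additional time. With probability at least $9/10$, all its calls are admissible and its output is within $\varepsilon$ of $\operatorname{tr}B$.*

> **Algorithm 1: TraceFromRidge**
>
> **Input:** a realization of an $N\times N$ Hermitian matrix $B$ with $\|B\|\le1/2$, and $\varepsilon$.
>
> 1. Realize a Hermitian $M$ with $\|M-\tan B\|\le\varepsilon/(2N)$.
> 2. For $j=1,\dots,t$, where $t=\lceil300(1+\ln N)/\varepsilon^2\rceil$:
>    - draw a fresh random phased permutation $V_j$;
>    - compute $Z_j=\frac\pi2\operatorname{sig}(M+\mathcal C(V_j))$ by Lemma 4.4.
> 3. Return $\frac1t\sum_jZ_j$.

Before proving the theorem, we show how to compute signatures.

### 4.1 A sparse sketch with no oversampling

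A signature is determined by the rank of a projection. To distinguish rank $k$ from rank $k+1$, we need a sketch that imposes exactly $k$ constraints and is well conditioned on a $k$-dimensional subspace. A Gaussian sketch is too dense, and Theorem 2.4 imposes $k/2$ constraints too many. We cancel the excess with auxiliary variables, using a chain of embeddings of geometrically decreasing size.

**Lemma 4.2.** *Let $1\le k\le N/2$, with $N$ moderate. In $\tilde O(N)$ time one can sample $G_0\in\mathbb R^{(k+p)\times N}$ and $G_1\in\mathbb R^{(k+p)\times p}$, where $p=O(k)$, with the following property. For each fixed $N\times k$ matrix $Y$ with orthonormal columns, with high probability:*

- *$G_0$ and $G_1$ have $\tilde O(N)$ nonzero entries and moderate norms;*
- *the square matrix $(\,G_0Y\ \ G_1\,)$ has an inverse of moderate norm.*

*Proof.* Choose $k_*=O(\log^4\kappa)$, at least $2$, so that Theorem 2.4 holds with high probability in the dimensions between $k_*$ and $k$. Put $k_0=k$, and put $k_i=\lceil k_{i-1}/2\rceil$ as long as $k_{i-1}>k_*$. At the first index $L$ with $k_{L-1}\le k_*$, put $k_L=0$. Then $L=O(\log\kappa)$. Define

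$$r_0=N,\qquad r_i=k_{i-1}+k_i\quad(1\le i\le L).$$

Draw independent matrices $S_i\in\mathbb R^{r_i\times r_{i-1}}$. For $i<L$, let $S_i$ be the embedding of Theorem 2.4 for dimension $k_{i-1}$. Let $S_L$ be a standard Gaussian matrix; it has at most $k_*$ rows. With high probability these matrices have $\tilde O(N)$ nonzero entries in total and moderate norms.

For $2\le i<L$ we have $r_{i-1}\le3k_{i-1}$. Applying Theorem 2.4 to three coordinate subspaces therefore gives $\|S_i\|\le2C_0$ with high probability.

For an $r_{i-1}\times k_{i-1}$ matrix $X$ with orthonormal columns, define

$$B_i(X)=\begin{pmatrix}S_iX&S_{i+1}^{\mathsf T}&&\\ &S_{i+2}&S_{i+3}^{\mathsf T}&\\ &&\ddots&\ddots\end{pmatrix},$$

where the staircase stops once $S_L$ has been used. The block rows have heights $r_i,r_{i+2},\dots$, and the block columns have widths $k_{i-1},r_{i+1},r_{i+3},\dots$. The matrix is square, because

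$$r_i-r_{i+1}+\dots\pm r_L=k_{i-1}.$$

Let $G_0$ be $S_1$ extended by zero rows, and let $G_1$ consist of the block columns of $B_1(Y)$ after the first. Thus $B_1(Y)=(\,G_0Y\ \ G_1\,)$.

Put $Y_0=Y$, and proceed through $i=1,\dots,L-1$. The matrix $Y_{i-1}$ will depend only on $S_1,\dots,S_{i-1}$. Hence, with high probability, $S_iY_{i-1}$ has smallest singular value at least $1/C_0$. Let $Q_i$ be an orthonormal basis of its range. Let $Y_i$ be an orthonormal basis of the orthogonal complement of that range, which has dimension $k_i$.

Multiplying the first block row of $B_i(Y_{i-1})$ by the orthogonal matrix $(\,Q_i\ \ Y_i\,)^{\mathsf T}$ produces

$$\begin{pmatrix}Q_i^{\mathsf T}S_iY_{i-1}&\big(\,Q_i^{\mathsf T}S_{i+1}^{\mathsf T}\ \ 0\,\big)\\ 0&B_{i+1}(Y_i)^{\mathsf T}\end{pmatrix}.$$

Writing $\beta_i=\|B_i(Y_{i-1})^{-1}\|$ and inverting this block triangular matrix, we get

$$\beta_i\le C_0+(1+C_0\|S_{i+1}\|)\,\beta_{i+1}.$$

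Finally, $B_L(Y_{L-1})=S_LY_{L-1}$ is a square standard Gaussian matrix. It satisfies $\Pr[\beta_L>K]=O(\sqrt{k_*}/K)$ [17], so $\beta_L$ is moderate with high probability. The multiplier in the recurrence is moderate for $i=L-1$ and is $O(1)$ for every other $i$. Since $L=O(\log\kappa)$, the number $\beta_1$ is moderate. ∎

### 4.2 Signatures from the oracle

**Lemma 4.3.** *Let $M$ have a real realization, and let $g$ be an explicit real vector of moderate norm. With one admissible instance and $\tilde O(m)$ time, we can find, with high probability, a number $\nu$ such that*

$$(\|Mg\|-1)/2\le\nu\le\sqrt\alpha\,(\|Mg\|+2).$$

*Proof.* Write $M=CR^{-1}D$, and choose a moderate $\Gamma\ge\max(1,\|R^{-1}Dg\|)$. Set

$$R_1=\begin{pmatrix}R&0\\-\Gamma C&I\end{pmatrix},\qquad b_1=\binom{Dg}{0},\qquad\text{so that}\qquad R_1^{-1}b_1=\binom{R^{-1}Dg}{\Gamma Mg}.$$

The norms of $R_1$, $R_1^{-1}$ and $b_1$ are moderate. Round $\Lambda R_1$ and $\Lambda b_1$ to an integer matrix $A'$ and an integer vector $b'$, keeping zero entries zero. For a sufficiently large moderate $\Lambda$, the smallest singular value of $A'$ is at least $1$ and $\|A'^{-1}b'-R_1^{-1}b_1\|\le1$. Hence

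$$\|Mg\|-1\le\|A'^{-1}b'\|/\Gamma\le\|Mg\|+2.$$

Since $A'A'^{\mathsf T}\succeq I$, the ridge value of $(A',b')$ satisfies

$$\tfrac12\|A'^{-1}b'\|^2\le\mathrm{Opt}\le\|A'^{-1}b'\|^2.\tag{4}$$

If the oracle returns $v$, take $\nu=\sqrt v/\Gamma$. ∎

**Lemma 4.4.** *Let $H$ be Hermitian and realizable, with $\|H^{-1}\|$ moderate. With high probability, $\operatorname{sig}H$ can be computed exactly using $\tilde O(1)$ admissible calls and $\tilde O(m)$ time.*

*Proof.* Pass to the real form, which doubles the signature. Append diagonal entries $\pm1$ so that the $N\times N$ projection $P=(I+\operatorname{sign}H)/2$ has rank between $1$ and $N/2$. We have $\operatorname{sig}H=2\operatorname{rank}P-N$. By binary search, it is enough to decide whether $\operatorname{rank}P\le k$ for a given $k\le N/2$.

Draw $G_0,G_1$ from Lemma 4.2, and consider

$$F=\begin{pmatrix}I-P&0\\G_0&G_1\end{pmatrix}.$$

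If $\operatorname{rank}P>k$, the space $\operatorname{range}(P)\times\mathbb R^p$ has dimension greater than $k+p$. So $F$ has a nonzero kernel.

If $\operatorname{rank}P\le k$, apply Lemma 4.2 to a $Y$ whose range contains that of $P$. For a moderate $K_0$ and all $x,z$,

$$\|(Px,z)\|\le K_0\|G_0Px+G_1z\|\le K_0\big(\|G_0x+G_1z\|+\|G_0\|\,\|(I-P)x\|\big).$$

Hence $\|Fw\|\ge\|w\|/K$ for all $w$, where $K$ is moderate.

Let $\delta\le1/(2K)$, with $1/\delta$ moderate. Lemmas 2.2 and 2.3 give a real realizable $\tilde F$ with $\|\tilde F-F\|\le\delta$. They also give a real realization of

$$M=(\tilde F^{\mathsf T}\tilde F+\delta^2I)^{-1}.$$

In the first case above, $\|M\|\ge1/(2\delta^2)$. In the second, $\|M\|\le4K^2$.

Let $g$ be a standard Gaussian vector. With high probability $\|M\|/K_1\le\|Mg\|\le K_1\|M\|$, where $K_1$ is moderate. None of $K$, $K_1$ and $\alpha$ depends on $\delta$. We may therefore choose $\delta$ to be an inverse power of $\kappa$ so small that

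$$\frac12\Big(\frac1{2\delta^2K_1}-1\Big)>\sqrt\alpha\,(4K^2K_1+2).$$

Lemma 4.3 then distinguishes the two cases. ∎

### 4.3 Wrapup

*Proof of Theorem 4.1.* Step 1 is possible by Lemma 2.3. By Weyl's inequality, and because $\arctan$ is $1$-Lipschitz,

$$|\operatorname{tr}\arctan M-\operatorname{tr}B|\le\varepsilon/2.$$

By Theorem 1.3 and Chebyshev's inequality, the average of the $Z_j$ is within $\varepsilon/2$ of $\operatorname{tr}\arctan M$, except with probability at most $4\pi^2/900<1/20$.

It remains to check that the signatures can be computed. By Lemmas 3.2 and 3.3, with high probability all the norms $\|(I-V_j)^{-1}\|$ and $\|(M+\mathcal C(V_j))^{-1}\|$ are moderate. Each $V_j$ has only $N$ nonzero entries, so $M+\mathcal C(V_j)$ is realizable by Lemma 2.2. Lemma 4.4 therefore applies. Since $t$ is moderate, a union bound over $j$ finishes the proof. ∎

## 5 Applications

*Proof of Theorem 1.2.* The matrix $AA^{\mathsf T}$ is realizable and has spectrum in $[\kappa^{-2},\kappa^4]$. By Lemma 2.3, realize a Hermitian $H$ with $\|H-\ln(AA^{\mathsf T})\|\le\varepsilon/(2n)$. Then $B=H/(10\ln\kappa)$ has norm at most $1/2$, and

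$$\big|\ln|\det A|-5\ln\kappa\cdot\operatorname{tr}B\big|\le\varepsilon/4.$$

Apply Theorem 4.1 to $B$ with error $\varepsilon/(10\ln\kappa)$. ∎

**Corollary 5.1.** *Let $X_1,\dots,X_p$ be real $n\times n$ matrices of norm at most $1$, where $p=\tilde O(1)$. Suppose each has at most $m$ nonzero entries, each of $O(\log\kappa)$ bits. With the resources and success probability of Theorem 1.2, one can estimate $\operatorname{tr}(X_1\cdots X_p)$ to within $\pm\varepsilon$.*

*Proof.* The product $X$ is realizable by Lemma 2.2. Apply Theorem 4.1 to $(X+X^{\mathsf T})/4$ with error $\varepsilon/2$. ∎

### 5.1 Problems equivalent to ridge regression

**Lemma 5.2.** *Let $H$ be Hermitian and realizable, and let $1/\delta$ be moderate. With high probability, the $j$-th largest eigenvalue of $H$ can be found to within $\pm\delta$ using $\tilde O(1)$ admissible calls and $\tilde O(m)$ time.*

*Proof.* Maintain an interval containing the eigenvalue, initially of moderate length. While its length exceeds $\delta$, choose $\theta$ uniformly from its middle third. With high probability $\|(H-\theta I)^{-1}\|$ is moderate. Lemma 4.4 then counts the eigenvalues above $\theta$, which lets us discard at least a third of the interval. After $O(\log\kappa)$ rounds we are done. ∎

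*Proof of Theorem 1.4.* We show that each problem is equivalent to implementing a ridge oracle with constant $\alpha$.

Suppose we have such an oracle. For problems 1 and 2, regard $\mathrm{Opt}$ as a realizable $1\times1$ matrix and apply Lemma 5.2. If $b\ne0$, both $\mathrm{Opt}$ and $1/\mathrm{Opt}$ are moderate, so additive accuracy gives relative accuracy. For problems 3 and 4, apply Lemma 5.2 to $A$ and to $AA^{\mathsf T}$, respectively. Problem 5 is solved by Theorem 1.2. For problem 6, apply Theorem 4.1 to $\frac12AA^{\mathsf T}(AA^{\mathsf T}+\lambda I)^{-1}$.

Conversely, problems 1 and 2 implement the oracle directly. For the other four, let $(A,b)$ be an oracle instance with $b\neq0$, and put

$$J=\begin{pmatrix}I&A\\A^{\mathsf T}&-I\end{pmatrix},\qquad c=\binom b0 .$$

We have $J^2=\operatorname{diag}(I+AA^{\mathsf T},\,I+A^{\mathsf T}A)$. Hence $\|J^{-1}\|\le1$ and $c^{\mathsf T}J^{-1}c=\mathrm{Opt}$. Taking a Schur complement shows that $J$ has $n$ eigenvalues of each sign.

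Let $\rho$ be a power of two with $\rho$ and $1/\rho$ moderate, and write $s=\rho\,\mathrm{Opt}$. For a large power of two $\mu$, consider the symmetric integer matrix

$$E=\begin{pmatrix}(\mu^2/\rho)J&\mu c\\ \mu c^{\mathsf T}&0\end{pmatrix}.$$

The Schur complement of its upper left block is $-s$. Therefore

$$E^{-1}=\begin{pmatrix}(\rho/\mu^2)J^{-1}&0\\0&0\end{pmatrix}-\frac1s\,ww^{\mathsf T},\qquad w=\binom{-(\rho/\mu)J^{-1}c}{1}.$$

So $E^{-1}$ is within $\kappa^{O(1)}/\mu$ of $\operatorname{diag}(0,\dots,0,-1/s)$. By Weyl's inequality, we can choose a moderate $\mu$ for which one eigenvalue of $E$ lies in $[-1.01s,-0.99s]$ and all the others have absolute value at least $100n(1+s)$. Since $E$ has exactly $n$ positive eigenvalues, the exceptional one is the $(n+1)$-st largest.

With $\rho=1$, problem 3 or problem 4 applied to $E$ gives $\mathrm{Opt}$ to within a constant factor. So does problem 5, because

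$$s=\frac{|\det E|}{|\det((\mu^2/\rho)J)|}.$$

For problem 6, the eigenvalue bounds give

$$\Big|\mathrm{sd}_1(E)-2n-\frac{s^2}{1+s^2}\Big|\le0.02.$$

An estimate with error $1/4$ is thus above $2n+\frac12$ if $s\ge3$, and below it if $s\le1/3$. Start from a $\rho$ for which $s\le1/3$, and double $\rho$ until the estimate exceeds $2n+\frac12$. This takes $O(\log\kappa)$ steps and ends with $1/3<s<6$, which determines $\mathrm{Opt}$ to within a constant factor. ∎

### 5.2 Running times

**Corollary 5.3.** *Suppose that $n\times n$ linear systems with $m$ nonzero $O(\log n)$-bit entries and polynomial condition number can be solved to any inverse polynomial relative residual in time $T(n,m)$. Let $\kappa=n^{O(1)}$. Then every problem in Theorem 1.4 can be solved in randomized time*

$$\tilde O\big(m+T(\tilde O(n),\tilde O(m))\big).$$

*The estimates of Theorem 1.2 and Corollary 5.1 take $1/\varepsilon^2$ times as long.*

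*Proof.* An admissible instance $(A',b')$ has polynomial condition number. So the solver can return $x$ with $\|x-A'^{-1}b'\|\le0.1\|A'^{-1}b'\|$. By (4), the number $2\|x\|^2$ is a valid oracle answer with $\alpha=5$. ∎

The solver of Peng and Vempala [16], with the improved analysis of Nie [15], has $T(n,m)=n^{2+o(1)}m^{(\omega-2)/(\omega-1)}$. The recent preprint of Kelner [12] gives $T(n,m)=\tilde O(mn)$. The latter yields a $(1+\varepsilon)$-approximation of $|\det A|$ in $\tilde O(mn/\varepsilon^2)$ bit operations, and any specified eigenvalue of a symmetric matrix in $\tilde O(mn)$ bit operations. None of our reductions depends on either solver.

## 6 Lower Bounds

The usual way to estimate a determinant with a solver is to apply functions of $A$ to chosen vectors. For symmetric $A$, this covers matrix-vector products, shifted solves, and the ridge solutions $A(A^2+\lambda I)^{-1}b$. We show that no method in this framework comes close to Theorem 1.2. The proof uses rotational invariance in the manner of [5].

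**Theorem 6.1.** *Suppose a randomized algorithm accesses a real symmetric $n\times n$ matrix $A$, with $I\preceq A\preceq5I$, only through adaptive queries $(f,v)\mapsto f(A)v$. If it approximates $\det A$ to within a factor $2$ with probability at least $2/3$, then it makes $\Omega(n)$ queries.*

*Proof.* We may assume that $n$ is even and large. Let $A=I+4P$, where $P$ is a uniformly random orthogonal projection of rank $r\in\{n/2,\,n/2+1\}$. Since $\det A=5^r$, the algorithm distinguishes the two ranks. Since $f(A)v=f(1)v+(f(5)-f(1))Pv$, we may assume that a query returns $Pv$.

The span of the earlier queries and answers is invariant under $P$, and $P$ is known on it. So we may assume that each query is a unit vector orthogonal to this span.

We claim that after $q\le n/4$ queries the span has dimension $2q$, and that, given the transcript, $P$ is a uniformly random projection of rank $r-q$ on its orthogonal complement. Suppose this holds for $q$. The next answer has the form

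$$Pv=\beta v+\sqrt{\beta(1-\beta)}\,u,\qquad \beta\sim\mathrm{Beta}\Big(\frac{r-q}2,\frac{n-r-q}2\Big),$$

where $u$ is independent of $\beta$ and uniform among the unit vectors of the complement that are orthogonal to $v$. Almost surely $0<\beta<1$. The plane spanned by $v$ and $u$ is then invariant, and $P$ has rank one on it. Invariance under the orthogonal maps that fix this plane and the earlier span proves the claim for $q+1$.

Thus only the law of $\beta$ depends on $r$. Put $a=n/4-q/2\ge n/8$. The conditional Kullback–Leibler divergence contributed by one query is

$$\mathrm{KL}\Big(\mathrm{Beta}(a,a)\,\Big\|\,\mathrm{Beta}(a+\tfrac12,a-\tfrac12)\Big)=\ln\frac{\Gamma(a+\frac12)\,\Gamma(a-\frac12)}{\Gamma(a)^2}=O(1/n).$$

The first equality uses the symmetry of $\mathrm{Beta}(a,a)$, and the second uses $(\ln\Gamma)''(x)=O(1/x)$ for $x\ge1$. By the chain rule and Pinsker's inequality, the two distributions of the transcript after $q$ queries have total variation distance $O(\sqrt{q/n})$. This distance must be at least $1/3$, so $q=\Omega(n)$. ∎

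## References

[1] J. Abbott, M. Bronstein and T. Mulders. Fast deterministic computation of determinants of dense matrices. ISSAC, 1999.

[2] M. Bafna and N. Vyas. Optimal fine-grained hardness of approximation of linear equations. ICALP, 2021. arXiv:2106.13210.

[3] W. Baur and V. Strassen. The complexity of partial derivatives. *Theoretical Computer Science*, 1983.

[4] P. Bourgade, C. Hughes, A. Nikeghbali and M. Yor. The characteristic polynomial of a random unitary matrix: a probabilistic approach. *Duke Mathematical Journal*, 2008.

[5] M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth. The gradient complexity of linear regression. COLT, 2020.

[6] S. Cappell, R. Lee and E. Miller. On the Maslov index. *Communications on Pure and Applied Mathematics*, 1994.

[7] S. Chenakkod, M. Dereziński, X. Dong and M. Rudelson. Optimal embedding dimension for sparse subspace embeddings. STOC, 2024.

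[8] A. Chowdhury, J. Yang and P. Drineas. An iterative, sketching-based framework for ridge regression. ICML, 2018.

[9] R. Frostig, C. Musco, C. Musco and A. Sidford. Principal component projection without principal component analysis. ICML, 2016.

[10] M. Hutchinson. A stochastic estimator of the trace of the influence matrix for Laplacian smoothing splines. *Communications in Statistics: Simulation and Computation*, 1989.

[11] P. Kacham and D. Woodruff. Sketching algorithms and lower bounds for ridge regression. ICML, 2022. arXiv:2204.06653.

[12] J. Kelner. Solving linear systems in $\tilde O(mn\log\frac\kappa\epsilon)$ bit operations. arXiv:2609.38101, 2026.

[13] P. Lloyd. Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states. *Journal of Physics C*, 1969.

[14] C. Musco, P. Netrapalli, A. Sidford, S. Ubaru and D. Woodruff. Spectrum approximation beyond fast matrix multiplication: algorithms and hardness. ITCS, 2018.

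[15] Z. Nie. Matrix anti-concentration inequalities with applications. STOC, 2022.

[16] R. Peng and S. Vempala. Solving sparse linear systems faster than matrix multiplication. SODA, 2021. arXiv:2007.10254.

[17] A. Sankar, D. Spielman and S.-H. Teng. Smoothed analysis of the condition numbers and growth factors of matrices. *SIAM Journal on Matrix Analysis and Applications*, 2006.

[18] L. N. Trefethen and J. A. C. Weideman. The exponentially convergent trapezoidal rule. *SIAM Review*, 2014.

[19] K. Wieand. Permutation matrices, wreath products, and the distribution of eigenvalues. *Journal of Theoretical Probability*, 2003.

## A Missing Proofs from Section 2

*Proof of Lemma 2.2.* For an explicit matrix $M$, take $C=M$ and $R=D=I$.

For a product $X_1\cdots X_p$ of explicit contractions, let $R$ be block bidiagonal, with identity blocks on the diagonal and $-X_1,\dots,-X_p$ above it. The nonzero blocks of $R^{-1}$ are the partial products. So $\|R^{-1}\|\le p+1$, and the upper right block is the full product.

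Adjoints and real forms are obtained by applying the same operation to the three factors, in reverse order for the adjoint. For a linear combination $\sum_ja_jC_jR_j^{-1}D_j$, take $R=\operatorname{diag}(R_j)$, place the $a_jC_j$ side by side, and stack the $D_j$.

For a product of two realizable matrices, take

$$C=(\,C_1\ \ 0\ \ 0\,),\qquad R=\begin{pmatrix}R_1&-D_1&0\\0&I&-C_2\\0&0&R_2\end{pmatrix},\qquad D=\begin{pmatrix}0\\0\\D_2\end{pmatrix}.$$

The upper right block of $R^{-1}$ is $R_1^{-1}D_1C_2R_2^{-1}$. Every nonzero block of $R^{-1}$ is a product of at most four matrices of moderate norm.

For the inverse of $M=CR^{-1}D$, use

$$\begin{pmatrix}R&D\\C&0\end{pmatrix}^{-1}=\begin{pmatrix}R^{-1}-R^{-1}DM^{-1}CR^{-1}&R^{-1}DM^{-1}\\M^{-1}CR^{-1}&-M^{-1}\end{pmatrix}.$$

The right side has moderate norm, and we extract and negate its lower right block.

Every construction only copies or rescales blocks and inserts identity matrices. So the bounds on dimension, sparsity and time are preserved. ∎

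*Proof of Lemma 2.3.* We use the trapezoidal rule, as in [18]. In cases 1 and 2, each eigenvalue $x$ of $H$ satisfies $1/K\le|x|\le K$ for a moderate $K$. We have

$$\operatorname{sign}x=\frac2\pi\int_{\mathbb R}\frac{xe^u}{x^2+e^{2u}}\,du,\qquad \ln x=\int_{\mathbb R}\Big(\frac{e^u}{1+e^u}-\frac{e^u}{x+e^u}\Big)du\quad(x>0).$$

On the strip $|\operatorname{Im}u|\le\pi/4$, both $e^u$ and $e^{2u}$ have nonnegative real part. Hence both integrands are analytic there and bounded in modulus by $K^2e^{-|\operatorname{Re}u|}$. Shifting the contour shows that their Fourier transforms at frequency $\tau$ are $O(K^2e^{-\pi|\tau|/4})$.

By Poisson summation, the trapezoidal rule with step $h\le1$ has error $O(K^2e^{-\pi^2/(2h)})$. Discarding the nodes with $|u|>T$ adds an error of $O(K^2e^{-T})$. Taking $T$ and $1/h$ to be $O(\log\kappa)$ therefore gives error at most $\delta$ with $O(\log^2\kappa)$ nodes.

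At each node $e^u$ is moderate. The matrices $H(H^2+e^{2u}I)^{-1}$ in case 1, and $(H+e^uI)^{-1}$ in case 2, are realizable by Lemma 2.2. So is the resulting linear combination, whose coefficients are real.

For case 3, write $\tan z=\sum_la_lz^l$. The coefficients are real and satisfy $|a_l|=O((2/3)^l)$, since the radius of convergence is $\pi/2>3/2$. For real $x$ with $|x|\le1/2$,

$$\frac1q\sum_{z^q=1}\frac{z\tan z}{z-x}=\sum_{\substack{l,j\ge0\\ l\equiv j\ (\mathrm{mod}\ q)}}a_lx^j=\tan x+O\big((2/3)^q\big).$$

The middle expression is real, so substituting $H$ for $x$ gives a Hermitian matrix. Each resolvent $(zI-H)^{-1}$ has norm at most $2$. Take $q=O(\log\kappa)$ and apply Lemma 2.2. ∎
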